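\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{\textbf{Scaling limits for random growth without regularisation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Hastings--Levitov type models ALE$(\alpha,\eta)$ with slit particles on the line $\alpha+\eta=0$. Previous disk limits for interacting models of this kind require the derivative of the cluster map to be regularised on a scale larger than the particles. We remove the regularisation altogether. For $|\alpha|<1$ we show that the cluster converges to a disk in the small-particle limit. For $0<\alpha<1$ and fixed particle parameter, it converges to a disk almost surely under capacity rescaling. For small $|\alpha|$ we bound the fluctuations by the square root of the particle parameter, as for HL$(0)$. Apart from the point $\alpha=1$, the range $|\alpha|<1$ is optimal: for $\alpha>1$ and for $\alpha\le-1$ the unregularised process has a finite lifetime.
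\end{abstract}

\tableofcontents

\section{Introduction}
Clusters that grow one small particle at a time appear in electrodeposition, in dielectric breakdown and in colonies of cells. The classical descriptions are the Eden model \cite{eden} and diffusion limited aggregation \cite{dla}. Hastings and Levitov \cite{HL} proposed to encode a planar cluster by a conformal map, and to let the derivative of this map on the boundary govern the next particle.

That derivative is very irregular. Existing proofs that an interacting model grows like a disk therefore smooth it, by evaluating it at a distance from the boundary much larger than a particle. Whether the disk survives without this smoothing is a basic open problem. We answer it, except at one value of the parameter, for the family of models which the heuristics of \cite{HL} place in the same class as HL$(0)$.

\subsection{Outline of the model}
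Let $\Delta=\{|z|>1\}$, $\TT=\{|z|=1\}$ and $K_0=\{|z|\le1\}$. We write $\av{g}=\frac1{2\pi}\int_0^{2\pi}g(\theta)\,d\theta$, and $|E|$ for the normalised length of a set of angles. The map $J(z)=z+2+1/z$ takes $\Delta$ conformally onto $\mathbb{C}\setminus[0,4]$. For $a>0$ the \emph{slit map} $f_a:\Delta\to\Delta$ is defined by
\begin{equation}\label{slit}
J(f_a(z))=e^aJ(z).
\end{equation}
It attaches a radial slit at $1$, and its capacity $\log f_a'(\infty)$ equals $a$. Set $f_{a,\theta}(z)=e^{i\theta}f_a(e^{-i\theta}z)$.

Fix $c>0$, $\alpha,\eta\in\mathbb{R}$ and a regularisation parameter $\sigma\ge0$. The aggregate Loewner evolution ALE$(\alpha,\eta)$ \cite{STV,NST2} is the Markov jump process $(\phi_t)$ with $\phi_0(z)=z$ which jumps from $\phi$ to $\phi\circ f_{a(\theta),\theta}$ at rate $\lambda(\theta)\,d\theta/2\pi$, where
\begin{equation}\label{model}
a(\theta)=c\,|\phi'(e^{\sigma+i\theta})|^{-\alpha},\qquad
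\lambda(\theta)=c^{-1}|\phi'(e^{\sigma+i\theta})|^{-\eta}.
\end{equation}
The unregularised model is the case $\sigma=0$. There, \eqref{model} makes sense for all but finitely many $\theta$, by Lemma \ref{extend} below. The original model HL$(\alpha)$ is the case $\eta=\sigma=0$.

The cluster is $K_t=\mathbb{C}\setminus\phi_t(\Delta)$, its capacity is $\cT_t=\log\phi_t'(\infty)$, and $N_t$ is the number of particles. We write $\hat\phi=\phi/\phi'(\infty)$ for the map rescaled by capacity. The \emph{lifetime} $t_*$ is the first time at which the jumps accumulate or the total rate $\av{\lambda}$ is infinite.

Capacity arrives at angle $\theta$ with density
\[
\rho(\theta)=a(\theta)\lambda(\theta)=|\phi'(e^{\sigma+i\theta})|^{-(\alpha+\eta)}.
\]
Hastings and Levitov argued that size and rate can be traded against each other, so that only $\alpha+\eta$ should matter on large scales. This predicts that ALE$(\alpha,-\alpha)$, for which $\rho\equiv1$, grows like a disk. These are the models we study. When $\sigma=0$ and $\alpha\neq0$ they are not small perturbations of HL$(0)$: after the first step, both $a$ and $\lambda$ take every value in $(0,\infty)$.

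\subsection{Previous work}
The model HL$(0)$ has no feedback and is well understood. Rohde and Zinsmeister \cite{RZ} constructed its limit under capacity rescaling. Norris and Turner \cite{NT} proved convergence to a disk as $c\to0$, and Silvestri \cite{Sil} found Gaussian fluctuations of order $\sqrt c$. See \cite{CLPZ} for recent results on its internal structure.

With feedback, disk limits have been proved under successively weaker regularisations. Johansson Viklund, Sola and Turner \cite{JST} assumed $\sigma\gg(\log(1/c))^{-1/2}$. Liddle and Turner \cite{LT} regularised at infinity and proved a disk limit under capacity rescaling. The strongest results we know are those of Norris, Silvestri and Turner \cite{NST1,NST2}, who prove a disk limit for $\alpha+\eta<1$ when $\sigma\ge c^{1/2-\epsilon}$, and for $\alpha+\eta=1$ under a stronger condition. A typical particle has diameter of order $\sqrt c$, so in all these works the growth rule cannot see individual particles. For much smaller $\sigma$, the known limits are curves: a slit for $\eta>1$ \cite{STV}, and SLE$_4$ for $\eta<-2$ \cite{Higgs}.

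Our method comes from \cite{LT}. There the map at an earlier time is evaluated at a point rescaled by the capacity still to arrive. Cauchy's formula makes this a martingale, and distortion theorems bound its increments with no knowledge of the cluster. Related decompositions appear in \cite{NT,Sil}. In \cite{LT} the capacities are deterministic. We use the same process when the capacities are random and irregular, rescaling by the \emph{expected} capacity still to arrive. That the mean equation does not depend on $\sigma$ when $\alpha+\eta=0$ is noted in \cite{NST2}.

The difficulty is then to show that the particles are small, although the derivative is unbounded above and below. For this we prove that a composition of $n$ slit maps behaves as though it were regularised at a polynomial scale in $n$. We combine this with an integral means inequality going back to Clunie and Pommerenke \cite{CP} and Makarov \cite{Mak}. Integral means were applied to growth models earlier in \cite{CM,RZ}.

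\subsection{Statement of results}
We begin with the parameters for which the unregularised model breaks down.

\begin{theorem}\label{life}
Let $\eta=-\alpha$, $\sigma=0$ and $c>0$. If $\alpha>1$ or $\alpha\le-1$, then $t_*<\infty$ almost surely.
\end{theorem}

So the trade between size and rate can fail without regularisation. Our main result is that it holds throughout the interval $|\alpha|<1$. We write $d_H$ for Hausdorff distance.

\begin{theorem}\label{disk}
Let $\eta=-\alpha$ and suppose that either
\begin{enumerate}
\item[(i)] $|\alpha|<1$ and $\sigma\ge0$, or
\item[(ii)] $\alpha\in\mathbb{R}$ and $\sigma\ge c^M$ for some fixed $M>0$.
\end{enumerate}
Then $t_*=\infty$ almost surely. There is $\delta>0$, depending only on $\alpha$ and, in case (ii), on $M$, with the following property. For each $T$ and all sufficiently small $c$, uniformly in $\sigma$, with probability at least $1-c^\delta$,
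\[
\sup_{t\le T}\ \sup_{|z|\ge1+c^\delta}\left|\frac{\phi_t(z)}{e^tz}-1\right|\le c^\delta
\qquad\text{and}\qquad
\sup_{t\le T}d_H(K_t,e^tK_0)\le c^\delta .
\]
\end{theorem}

Case (i) includes $\sigma=0$. Case (ii) improves the condition $\sigma\ge c^{1/2-\epsilon}$ of \cite{NST2} to an arbitrary power of $c$ on the whole line $\alpha+\eta=0$. Next we keep $c$ fixed and rescale by capacity.

\begin{theorem}\label{shape}
Let $\eta=-\alpha$ with $0<\alpha<1$, and fix $c>0$ and $\sigma\ge0$. Almost surely, as $t\to\infty$, we have $\cT_t\to\infty$,
\[
d_H(e^{-\cT_t}K_t,K_0)\to0\qquad\text{and}\qquad \sup_{|z|\ge r}|\hat\phi_t(z)/z-1|\to0\quad\text{for all }r>1.
\]
\end{theorem}

For small $|\alpha|$ the error is at most of the order $\sqrt c$ known for HL$(0)$.

\begin{theorem}\label{fluct}
Let $\eta=-\alpha$ with $|\alpha|<1/12$, and let $T>0$. There is $C=C(\alpha,T)$ such that for all $c\le1$, $\sigma\ge0$, $t\le T$, $z\in\Delta$ and $0<\gamma\le1$,
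\[
\PP\left(\left|\frac{\phi_t(z)}{e^tz}-1\right|>\gamma\right)\le\frac{Cc}{\gamma^2\min(|z|-1,1)^2}.
\]
Moreover, $cN_T$ and $(cN_T)^{-1}$ are tight as $c\to0$, uniformly in $\sigma$.
\end{theorem}

The method also gives a disk limit for the original HL$(\alpha)$ when $\alpha^2\log(1/c)\to0$; see Corollary \ref{HLcor}. We do not prove such a limit for HL$(\alpha)$ with $\alpha\ne0$ fixed. Nor do we treat ALE$(1,-1)$ with $\sigma=0$, or identify the law of the fluctuations.

\subsection{Outline of the paper}
Section 2 contains deterministic estimates on the derivative of a composition of slit maps. In Section 3 we count particles and prove Theorem \ref{life}. Section 4 introduces the martingale and gives a pointwise estimate. In Section 5 we make this estimate uniform and prove Theorems \ref{disk} and \ref{shape}. Theorem \ref{fluct} is proved in Section 6.

Constants $C$ may change from line to line. They may depend on $\alpha$, $M$ and any subscripts, but not on $c$ or $\sigma$ unless we say so.

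\section{The derivative on the boundary}
In this section $\phi=f_1\circ\dots\circ f_n$, where $f_j=f_{a_j,\theta_j}$ and the capacities and angles are arbitrary.

\subsection{Classical estimates}
We use Koebe's one-quarter, growth and distortion theorems, and the following bounds for maps univalent in $\Delta$ \cite{Gol,Pom}:
\begin{equation}\label{koebe}
\bigl|\log|\hat\phi'(z)|\bigr|\le-\log(1-|z|^{-2}),\qquad
\left|\frac{z\phi''(z)}{\phi'(z)}\right|\le\frac6{|z|^2-1}.
\end{equation}
The set omitted by $\hat\phi$ contains $0$ and has diameter at most $4$. By the maximum principle,
\begin{equation}\label{size}
|\hat\phi(z)-z|\le5,\qquad 1\le|\phi(z)/z|\le4\phi'(\infty).
\end{equation}
The next lemma is a form of the inequality of \cite{CP,Mak}.

\begin{lemma}\label{means}
For all $p\in\mathbb{R}$ and $y>0$, we have $\log\av{|\hat\phi'(e^{y+i\theta})|^p}\le Cp^2\log(2+1/y)$.
\end{lemma}
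\begin{proof}
Call the average $m(y)$. Since $\log|\hat\phi'(e^{y+i\theta})|$ is harmonic in $(y,\theta)$, we have $m''=p^2\av{|\hat\phi'|^p|z\phi''/\phi'|^2}$. By \eqref{koebe},
\[
(\log m)''\le m''/m\le36p^2(e^{2y}-1)^{-2}.
\]
Both $\log m$ and its derivative vanish at infinity. Integrating twice gives $\log m(y)\le36p^2\int_y^\infty x(e^{2x}-1)^{-2}dx$, which implies the claim.
\end{proof}

\subsection{The singular set}
The bound above is useless at $y=0$. To reach the boundary we use the shape of the particles.

Define $\beta=\beta(a)\in(0,\pi)$ by $\cos^2(\beta/2)=e^{-a}$. By \eqref{slit}, $f_a$ maps the \emph{base arc} $\{e^{ix}:|x|<\beta\}$ onto the slit. It maps $\{e^{ix}:\beta<|x|\le\pi\}$ bijectively onto $\TT\setminus\{1\}$. On the latter set $f_a(e^{ix})=e^{iw}$ with $\cos(w/2)=e^{a/2}\cos(x/2)$, and differentiating gives
\begin{equation}\label{old}
|f_a'(e^{ix})|^2=1+\frac{e^a-1}{\sin^2(w/2)}.
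\end{equation}
Let $S_0=\emptyset$ and
\[
S_j=\{z\in\TT:f_j(z)\in S_{j-1}\}\cup\{e^{i\theta_j},e^{i(\theta_j\pm\beta(a_j))}\}.
\]
The \emph{singular set} of $\phi$ is $S=S_n$. It has at most $3n$ points.

\begin{lemma}\label{extend}
Let $e^{i\theta}\notin S$ and $r=\min(1,\dist(e^{i\theta},S))$. Then $\phi$ extends to a univalent function on the disk $B(e^{i\theta},r/10)$. Moreover, $\phi$ maps each component of $\TT\setminus S$ either into $\TT$ or into $\Delta$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the component of $\TT\setminus S$ containing $e^{i\theta}$. Put $H_j=f_{j+1}\circ\dots\circ f_n$, with $H_n$ the identity, and let $j$ be the least index with $H_j(\Gamma)\subset\TT$. By downward induction from $n$, the map $H_j$ is injective on $\Gamma$ and $H_j(\Gamma)$ avoids $S_j$. Either $j=0$, or $H_j(\Gamma)$ lies in one half of the base arc of $f_j$, in which case $\phi(\Gamma)\subset\Delta$. This proves the last assertion.

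By Schwarz reflection, $H_j$ extends univalently to $B(e^{i\theta},r)$, and the extension omits $S_j$. If $j=0$ we are done. Otherwise let $w=H_j(e^{i\theta})$ and $s=\dist(w,S_j)$. The one-quarter theorem gives $r|H_j'(e^{i\theta})|\le4s$, so the growth theorem gives
\[
H_j\bigl(B(e^{i\theta},r/10)\bigr)\subset B(w,s/2).
\]
By symmetry we may suppose that $\theta_j=0$ and $0<\arg w<\beta=\beta(a_j)$. Let
\[
\Omega=\{\operatorname{Im}z>0\}\setminus\{e^{ix}:\beta\le x<\pi\}.
\]
The map $J$ is injective on $\Omega$, and $e^{a_j}J$ omits $[0,4]$ there. So \eqref{slit} extends $f_j$ to a univalent map $\Omega\to\Delta$. The points $1$, $-1$ and the removed arc are at distance at least $s$ from $w$. In particular $\operatorname{Im}w\ge s/\sqrt2$, and $B(w,s/2)\subset\Omega$. Hence $(f_1\circ\dots\circ f_{j-1})\circ f_j\circ H_j$ is the required extension.
\end{proof}

By the distortion theorem there is an absolute constant $\epsilon_1>0$ such that the function
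$d(\theta)=\epsilon_1\min(1,\dist(e^{i\theta},S))$ satisfies
\begin{equation}\label{flat}
\left|\log\frac{|\phi'(e^{y+ix})|}{|\phi'(e^{i\theta})|}\right|\le1
\qquad\text{for }0\le y\le d(\theta),\ |x-\theta|\le d(\theta).
\end{equation}
Counting the points of $S$ gives, for $r>0$ and $0\le p<1$,
\begin{equation}\label{count}
|\{d<r\}|\le C(n+1)r,\qquad \av{d^{-p}}\le C_p(n+1)^p.
\end{equation}

\begin{corollary}\label{moments}
Let $\sigma\ge0$, $u(\theta)=\log|\hat\phi'(e^{\sigma+i\theta})|$ and $\Lambda=\log(2+\min(n,1/\sigma))$. Then $\av u=0$, and there is an absolute constant $A$ such that
\begin{align}
\av{e^{p|u|}}&\le C_p(n+1)^p&&\text{for }0\le p<1,\label{crude}\\
\av{e^{pu}}&\le Ce^{Ap^2\Lambda}&&\text{for }|p|\le1/2.\label{gauss}
\end{align}
\end{corollary}
\begin{proof}
We have $|u|\le\log(C/d)$ for every $\sigma$. This follows from \eqref{koebe} when $\sigma\ge d(\theta)$, and from \eqref{koebe} and \eqref{flat} otherwise. Now \eqref{crude} follows from \eqref{count}. The mean value property gives $\av u=0$ for $\sigma>0$, and dominated convergence extends this to $\sigma=0$.

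Let $y=(n+2)^{-2}$. If $\sigma\ge y$, then \eqref{gauss} follows from Lemma \ref{means}. Suppose $\sigma<y$. On $\{d\ge y\}$, the function $u$ differs from $\log|\hat\phi'(e^{y+i\theta})|$ by at most $2$, so Lemma \ref{means} applies again. The set $\{d<y\}$ contributes at most $C\av{d^{-1/2}\ind_{d<y}}\le C(n+1)\sqrt y\le C$.
\end{proof}

\section{The lifetime of the process}
Throughout this section $\eta=-\alpha$.

\subsection{The case where $|\alpha|<1$}
\begin{lemma}\label{number}
If $|\alpha|<1$, the increasing process $Z_t=(N_t+1)^{1-|\alpha|}$ has a compensator with density at most $Cc^{-1}e^{|\alpha|\cT_t}$. If $|\alpha|<1$ or $\sigma>0$, then $t_*=\infty$ almost surely.
\end{lemma}
\begin{proof}
By \eqref{crude}, the total rate is at most $Cc^{-1}e^{|\alpha|\cT_t}(N_t+1)^{|\alpha|}$. The next jump of $Z$ is at most $(N_t+1)^{-|\alpha|}$. This proves the first claim.

Let $T_n$ be the $n$th jump time. Since $\rho\equiv1$, we have $\EE\cT_{t\wedge T_n}=\EE(t\wedge T_n)\le t$. So $\cT$ is almost surely bounded on $[0,t\wedge t_*)$. The first claim shows that only finitely many jumps occur before time $t$ while $\cT$ stays below a given level. If $\sigma>0$, the same is true for every $\alpha$, because \eqref{koebe} bounds the total rate in terms of $\cT$, $c$ and $\sigma$.
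\end{proof}

\subsection{The case where $\alpha>1$ or $\alpha\le-1$}
For $\alpha>1$, each new slit screens the nearby boundary, and this raises the rate at which particles attach there. We show that the effect compounds.

\begin{proof}[Proof of Theorem \ref{life}]
The map $f_a$ is analytic at $1$ and $f_a'(1)=0$. So $\av{|f_a'|^\alpha}=\infty$ for $\alpha\le-1$. For $\alpha\ge2$, the substitution $x\mapsto w$ in \eqref{old} shows that the same average is infinite. In both cases $t_*$ is the first jump time.

Now let $1<\alpha<2$. In this proof constants may depend on $c$. Let $\phi$ be the state after $n\ge1$ particles, and set $D(\theta)=|\phi'(e^{i\theta})|^\alpha$ and $I_n=\av D$. We may assume that the $I_n$ are finite, as otherwise the process has ended. Given the sequence of states, the holding times are exponential with means $c/I_n$. It is therefore enough to show that $\sum1/I_n<\infty$.

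The next angle $\theta$ has density $D/I_n$, and the next capacity is $a=c/D(\theta)$. Discarding the base arc and changing variables as in \eqref{old},
\[
I_{n+1}\ge\frac1{2\pi}\int_0^{2\pi}D(w)\left(1+\frac{e^a-1}{\sin^2((w-\theta)/2)}\right)^{(\alpha-1)/2}dw\ \ge I_n.
\]
Let $m=\min(d(\theta),\sqrt a)$. On $|w-\theta|\le m$ we have $D(w)\ge e^{-2}D(\theta)$ by \eqref{flat}. There the second factor exceeds $1$ by at least a constant times $(a/m^2)^{(\alpha-1)/2}$. Hence, for some $c_1>0$,
\[
I_{n+1}-I_n\ge c_1\min\left(D(\theta)^{1/2},\ D(\theta)^{(3-\alpha)/2}d(\theta)^{2-\alpha}\right).
\]
Put $\kappa=(\alpha-1)/(3-\alpha)\in(0,1)$. If the minimum is less than $B$, then $D(\theta)<B^2$ or $D(\theta)<B^{1+\kappa}d(\theta)^{\kappa-1}$. By \eqref{count}, the conditional probability of this is at most
\[
\bigl(B^2+CB^{1+\kappa}n^{1-\kappa}\bigr)/I_n .
\]
Take $B=100I_n/(c_1n)$. The bound becomes $CI_n/n^2+C(I_n/n^2)^\kappa$. So there is $\epsilon>0$ such that, with conditional probability at least $1/2$,
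\begin{equation}\label{success}
I_n>\epsilon n^2\qquad\text{or}\qquad I_{n+1}\ge(1+100/n)I_n.
\end{equation}
By Azuma's inequality and Borel--Cantelli, for all large $j$, \eqref{success} holds for at least a quarter of the indices $n\in[2^j,2^{j+1})$. Since $I_n$ is nondecreasing, it follows that
\[
I_{2^{j+1}}\ge\min(\epsilon4^j,\,8I_{2^j})
\]
for all large $j$. Thus $\liminf I_n/n^2>0$, and $\sum1/I_n<\infty$.
\end{proof}

\section{Pointwise convergence}
In this section $\alpha$ and $\eta$ are arbitrary, and we assume that $t_*=\infty$ almost surely. We write $a_t$ and $\rho_t$ for the functions $a$ and $\rho$ in state $\phi_t$. All errors will be controlled by
\[
\cE_t(\theta)=\min(a_t(\theta),1)+|\rho_t(\theta)-1|.
\]
The second term vanishes when $\eta=-\alpha$.

\subsection{Estimates}
We first bound the size of the particles. Let $\Lambda_t=\log(2+\min(N_t,1/\sigma))$.

\begin{lemma}\label{small}
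If $0<b\le1$ and $|\alpha|b\le1/2$, then
\[
\av{\min(a_t,1)}\le\av{a_t^b}\le Cc^b\exp\left(-\alpha b\cT_t+A\alpha^2b^2\Lambda_t\right).
\]
\end{lemma}
\begin{proof}
We have $a_t=ce^{-\alpha\cT_t}e^{-\alpha u}$. Apply \eqref{gauss} with $p=-\alpha b$.
\end{proof}

The point is that the loss is quadratic in $b$, while the gain is linear. A polynomial bound on $N_t$ is therefore enough.

To study one step we pass to the half-plane $\HH=\{\re\xi>0\}$. A composition $g$ of slit maps lifts to the univalent map
\[
\tilde g(\xi)=\xi+\log\bigl(g(e^\xi)/e^\xi\bigr)
\]
of $\HH$ into itself, where the logarithm is real at infinity. Lifting respects composition. Differentiating \eqref{slit} in $a$ shows that $\tilde f_{a,\theta}$ is the time-$a$ flow of the vector field $P(\xi-i\theta)$, where $P(\xi)=\coth(\xi/2)$. By Cauchy's formula,
\begin{equation}\label{cauchy}
\av{P(\xi-i\theta)}=1,\qquad\av{P'(\xi-i\theta)}=0.
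\end{equation}

Let $U_g$ be any one of the three functions
\[
\tilde g,\qquad \log|\tilde g'|,\qquad \log\re\tilde g .
\]
The last two are needed only in Section 6. In each case $U_{g\circ f}=U_g\circ\tilde f+\chi\log|\tilde f'|$, where $\chi=1$ for the second function and $\chi=0$ otherwise. With $Y=\min(\re\xi,1)$, we have, uniformly in $g$,
\begin{equation}\label{grad}
|\nabla U_g(\xi)|\le C/Y,\qquad|\nabla^2U_g(\xi)|\le C/Y^2.
\end{equation}
For the first function, $\exp$ is injective on $\tilde g(B(\xi,Y))$, so this set contains no disk of radius greater than $\pi$. The one-quarter theorem gives $Y|\tilde g'(\xi)|\le4\pi$, and Cauchy's estimate bounds $\tilde g''$. For the second function we use the distortion theorem and Cauchy's estimate. For the third we use Harnack's inequality.

Let $k=k(\xi,\theta)=\min(1,\dist(\xi-i\theta,2\pi i\mathbb{Z}))$, so that $k\ge Y$.

\begin{lemma}\label{taylor}
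Let $\psi(a,\theta)=U_{g\circ f_{a,\theta}}(\xi)$, and let $\dot\psi$ be its derivative in $a$. Then $\langle\dot\psi(0,\theta)\rangle$ is the derivative of $U_g$ at $\xi$ in the real direction. There is an absolute $\epsilon_0\in(0,1)$ such that, for $0\le a\le\epsilon_0Yk$,
\[
|\dot\psi(a,\theta)|\le C(Yk)^{-1},\qquad|\ddot\psi(a,\theta)|\le C(Yk)^{-2}.
\]
\end{lemma}
\begin{proof}
We have $\dot\psi=\nabla U_g\cdot P+\chi\re P'$. Here $U_g$ is evaluated at $\xi_a=\tilde f_{a,\theta}(\xi)$, and $P$ and $P'$ at $\xi_a-i\theta$. The first claim follows from \eqref{cauchy}.

For $j\le2$ we have $|P^{(j)}|\le Ck^{-j-1}$. So, if $\epsilon_0$ is small, $|\xi_a-\xi|\le Y/2$ for $a\le\epsilon_0Yk$. In this range $Y$ and $k$ change by bounded factors. By \eqref{grad},
\[
|\dot\psi|\le C(Y^{-1}k^{-1}+k^{-2}),\qquad
|\ddot\psi|\le C(Y^{-2}k^{-2}+Y^{-1}k^{-3}+k^{-4}).
\]
It remains to use $k\ge Y$.
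\end{proof}

\subsection{Results}
Fix times $s_0\le s\le t$ and a point $\xi\in\HH$. For $r\in[s,t]$ let $G_r=\phi_{s_0}^{-1}\circ\phi_r$ and
\[
X_r=U_{G_r}(\xi+t-r).
\]
For $s_0=0$ and the first choice of $U$, this is $\log\phi_r(e^{t-r}z)$ with $z=e^\xi$, the analogue of the martingale of \cite{LT}. Let $Y_r$ and $k_r(\theta)$ be the values of $Y$ and $k$ at $\xi+t-r$.

\begin{proposition}\label{point}
For every stopping time $\tau$ and every $0<\gamma\le1$,
\[
\PP\left(\sup_{s\le r\le t\wedge\tau}|X_r-X_s|>\gamma\right)
\le\frac C{\gamma^2}\,\EE\int_s^t\ind_{r<\tau}V_r\,dr,
\qquad V_r=\av{\frac{\cE_r}{Y_r^2k_r^2}}.
\]
\end{proposition}
\begin{proof}
We omit the subscript $r$. Call a particle \emph{large} if $a>\epsilon_0Yk$, and \emph{small} otherwise. We shall use
\begin{equation}\label{elem}
\rho\min(a,1)\le\cE,\qquad
\ind_{\rm large}\le\frac{\min(a,1)}{\epsilon_0Yk},\qquad
\frac{\ind_{\rm large}}a\le\frac{\min(a,1)}{(\epsilon_0Yk)^2}.
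\end{equation}
Since $\lambda=\rho/a$, large particles arrive at rate at most $CV$. The probability that one arrives during $(s,t\wedge\tau]$ is thus bounded as required.

Let $X'$ be obtained from $X$ by deleting the jumps caused by large particles. A particle at $\theta$ changes $X$ by $\Psi(\theta)=\psi(a(\theta),\theta)-\psi(0,\theta)$, where $\psi$ is as in Lemma \ref{taylor}. Write $\dot\psi_0=\dot\psi(0,\theta)$. By that lemma, between jumps $X$ has derivative $-\langle\dot\psi_0\rangle$. The drift of $X'$ is therefore
\begin{align*}
\av{\rho\ind_{\rm small}\Psi/a}-\langle\dot\psi_0\rangle
={}&\av{\rho\ind_{\rm small}(\Psi/a-\dot\psi_0)}\\
&-\av{\rho\ind_{\rm large}\dot\psi_0}+\av{(\rho-1)\dot\psi_0}.
\end{align*}
For small particles, $|\Psi/a-\dot\psi_0|\le Ca(Yk)^{-2}$ and $|\Psi|\le Ca(Yk)^{-1}$. Together with \eqref{elem}, this bounds each of the three terms by $CV$. The martingale part of $X'$ has predictable quadratic variation with density $\av{\rho\ind_{\rm small}|\Psi|^2/a}\le CV$. Apply Markov's inequality to the drift and Doob's inequality to the martingale.
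\end{proof}

\section{Uniform convergence in the exterior disk}
We first apply Proposition \ref{point} on a net of points, and then pass from the maps to the clusters.

\begin{lemma}\label{net}
Let $s\ge0$, $L\ge1$ and $0<\gamma\le1/2$, and let $\tau$ be a stopping time. Outside an event of probability at most
\[
CL\gamma^{-10}\,\EE\int_s^{s+L+1}\ind_{r<\tau}\av{\cE_r}dr,
\]
we have $\bigl|\log\bigl(\phi_t(z)/\phi_s(e^{t-s}z)\bigr)\bigr|\le\gamma$ for all $s\le t\le(s+L)\wedge\tau$ and all $|z|\ge e^\gamma$.
\end{lemma}
\begin{proof}
For $\re w>t$ let $D_t(w)=\tilde\phi_t(w-t)-\tilde\phi_s(w-s)$. Choose a net of mesh $\epsilon\gamma^2$, with $\epsilon$ a small absolute constant, in the rectangle
\[
s+\gamma/2\le\re w\le s+L+1,\qquad0\le\operatorname{Im}w\le2\pi.
\]
It can be taken to have at most $CL\gamma^{-4}$ points. At a net point $w$, apply Proposition \ref{point} with terminal time $t_w=\re w-\gamma/2$ and $\xi=w-t_w$. Here $k_r\ge Y_r\ge\gamma/2$. Outside an event of the stated probability, $|D_t(w)|\le\gamma/2$ for all net points $w$ and all $t\in[s,t_w\wedge\tau]$.

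By \eqref{grad}, $|D_t'|\le C/\gamma$ on $\re w\ge t+\gamma/2$. Hence, for $s\le t\le(s+L)\wedge\tau$, we have $|D_t|\le\gamma$ on the line $\re w=t+\gamma$. As a function of $z=e^{w-t}$, $D_t$ is the logarithm in the statement and is holomorphic at infinity. The maximum principle completes the proof.
\end{proof}

\begin{lemma}\label{haus}
Let $R>0$ and $0<\gamma\le1$. Suppose that $|\log(\phi_t(z)/(Re^tz))|\le\gamma$ for all $t\in[t_1,t_2]$ and $|z|\ge e^\gamma$. Then $K_{t_2}\subset Re^{t_2+2\gamma}K_0$, and each $w$ with $Re^{t_1}\le|w|\le Re^{t_2}$ lies within $C\gamma Re^{t_2}$ of $K_{t_2}$.
\end{lemma}
\begin{proof}
The image of $\{|z|=e^\gamma\}$ under $\phi_{t_2}$ surrounds $K_{t_2}$, which gives the inclusion. Write $w=Re^{t+i\theta}$ and take $z=e^{2\gamma+i\theta}$. Then $|\phi_t(z)-w|\le C\gamma Re^t$, and Cauchy's estimate gives $|\phi_t'(z)|\le CRe^t$. By the one-quarter theorem,
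\[
\dist(\phi_t(z),K_t)\le4(|z|-1)|\phi_t'(z)|\le C\gamma Re^t.
\]
Finally, $K_t\subset K_{t_2}$.
\end{proof}

\subsection{The small-particle limit}
\begin{proof}[Proof of Theorem \ref{disk}]
Lemma \ref{number} gives $t_*=\infty$. We may take $T\ge1$. In case (i), set $M=2/(1-|\alpha|)$ and let $\tau$ be the first time that $\cT_t>T+1$ or $N_t>c^{-M}$. By Lemma \ref{number},
\[
\PP(N_{T\wedge\tau}>c^{-M})\le c^2\,\EE Z_{T\wedge\tau}\le C_Tc .
\]
In case (ii), let $\tau$ be the first time that $\cT_t>T+1$.

In both cases, for small $c$, we have $\Lambda_t\le(M+1)\log(1/c)$ for $t<\tau$. Choose $b\in(0,1]$ with $|\alpha|b\le1/2$ and $A\alpha^2b(M+1)\le1/2$. Lemma \ref{small} gives
\[
\av{\cE_t}\le C_Tc^{b/2}\qquad\text{for }t<\tau.
\]
Apply Lemma \ref{net} with $s=0$, $L=T$ and $\gamma=c^{b/40}$. Outside an event of probability $C_Tc^{b/4}$,
\[
|\log(\phi_t(z)/(e^tz))|\le\gamma\qquad\text{for all }t\le T\wedge\tau,\ |z|\ge e^\gamma.
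\]
Letting $z\to\infty$ gives $\cT_{T\wedge\tau}\le T+\gamma$. So $\tau>T$, unless the particle count has exceeded $c^{-M}$ in case (i). The Hausdorff bound follows from Lemma \ref{haus} with $R=1$ and $t_1=0$, since $K_0\subset K_t$. We may take $\delta=b/50$.
\end{proof}

\begin{corollary}\label{HLcor}
Let $\eta=\sigma=0$, and let $\alpha=\alpha(c)$ satisfy $\alpha^2\log(1/c)\to0$ as $c\to0$. Then $\sup_{t\le T}d_H(K_t,e^tK_0)\to0$ in probability, for each $T$.
\end{corollary}
\begin{proof}
Here $N$ is a Poisson process of rate $1/c$. Let $\tau$ be the first time that $\cT_t>T+1$ or $N_t>c^{-2}$. Put $p=(\log(1/c))^{-1/2}$ and $v=\log|\phi_t'(e^{i\theta})|$. For small $c$ and $t<\tau$, \eqref{gauss} gives $\av{e^{p|v|}}\le C_T$. Once $|\alpha|\le p/2$,
\[
|\rho_t-1|=|e^{-\alpha v}-1|\le(2|\alpha|/p)\,e^{p|v|}.
\]
Since $a_t=c\rho_t$, we obtain $\av{\cE_t}\le C_T(c+|\alpha|/p)\to0$. Conclude from Lemmas \ref{net} and \ref{haus} as before.
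\end{proof}

\subsection{Capacity rescaling}
Now $c$ is fixed, $\eta=-\alpha$ and $0<\alpha<1$.

\begin{lemma}\label{integrable}
Almost surely, $\cT_t\to\infty$ and $\int_0^\infty\av{\cE_t}dt<\infty$.
\end{lemma}
\begin{proof}
We write $W_1,W_2,\dots$ for almost surely finite random variables. By Lemma \ref{number},
\[
W_1=\int_0^\infty(1+t)^{-2}e^{-\alpha\cT_{t-}}\,dZ_t
\]
has finite mean. Hence $Z_t\le1+W_1(1+t)^2e^{\alpha\cT_t}$ for all $t$. With $M=2/(1-\alpha)$, this gives
\[
\Lambda_t\le M(\cT_t+\log(2+t))+W_2.
\]
Choose $b\in(0,1/2]$ with $A\alpha bM\le1/2$. By Lemma \ref{small},
\begin{equation}\label{decay}
\av{\cE_t}\le\av{a_t^b}\le W_3\bigl((2+t)e^{-\cT_t}\bigr)^{\alpha b/2}.
\end{equation}
By Markov's inequality, $\max(a_t,1)\le W_4(2+t)^{1/2}$ on at least half of the circle.

Consider the sum of $\min(a,1)$ over the particles attached by time $t$. Its compensator is
\[
\int_0^t\av{\min(1,1/a_r)}dr\ge\frac1{2W_4}\int_0^t(2+r)^{-1/2}dr.
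\]
The compensated sum has predictable quadratic variation at most this compensator. By the strong law for martingales, the sum is asymptotic to its compensator. So $\cT_t\ge\sqrt t/W_5$ for all large $t$, and the right side of \eqref{decay} is integrable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}]
Let $\tau_m$ be the first time that $\int_0^t\av{\cE_r}dr$ reaches $m$. By Lemma \ref{integrable}, almost surely $\tau_m=\infty$ for some integer $m$. Fix $\gamma$ and $L$, and apply Lemma \ref{net} with $\tau=\tau_m$ on each interval $[s,s+2L]$, $s\in\mathbb{N}$. The exceptional probabilities sum to at most $C_{L,\gamma}m$. By Borel--Cantelli, almost surely, for all large integers $s$,
\[
\bigl|\log\bigl(\phi_t(z)/\phi_s(e^{t-s}z)\bigr)\bigr|\le\gamma
\qquad\text{for }t\in[s,s+2L],\ |z|\ge e^\gamma .
\]
If $t\ge s+L$, then \eqref{size} gives $\phi_s(e^{t-s}z)=Re^tz\,(1+O(e^{-L}))$, where $R=e^{\cT_s-s}$. So the hypothesis of Lemma \ref{haus} holds on $[s+L,s+2L]$ with $\gamma'=\gamma+Ce^{-L}$ in place of $\gamma$. Letting $z\to\infty$ gives $|\cT_t-\log(Re^t)|\le\gamma'$ on this interval.

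Every large $t$ lies in $[s+2L-1,s+2L]$ for some integer $s$. For such $t$ we have $|\log(\hat\phi_t(z)/z)|\le2\gamma'$ on $|z|\ge e^{\gamma'}$. Lemma \ref{haus} with $t_1=s+L$ and $t_2=t$, together with $0\in K_t$, gives $d_H(e^{-\cT_t}K_t,K_0)\le C\gamma'$. Let $\gamma\to0$ and $L\to\infty$ along sequences.
\end{proof}

\section{Fluctuations for $|\alpha|<1/12$}
So far we have allowed the derivative to be as large or as small as a power of $c$. We now show that it is typically of order one. The proof is a bootstrap: the martingale shows that recent particles cover most of the boundary, so only their singular points matter.

Let $\eta=-\alpha$, $|\alpha|<1/12$ and $c\le1$. Fix $T$, and let $\tau$ be the first time that $\cT_t>T+1$. Constants in this section may depend on $T$. Set
\[
v_t=\log|\phi_t'(e^\sigma)|,\qquad Q=1+\sup_{t\le T}\EE\bigl[e^{|\alpha v_t|};\,t<\tau\bigr].
\]
The law of the process is invariant under rotations, and rotations do not change $\tau$. So $Q$ is finite, by \eqref{crude} and Lemma \ref{number}. For the same reason, for all $\theta$ and $t\le T$,
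\begin{equation}\label{Qbounds}
\EE[a_t(\theta);t<\tau]\le cQ,\qquad\EE[\lambda_t(\theta);t<\tau]\le Q/c.
\end{equation}
Since $\av{k^{-2}}\le C/Y$, Proposition \ref{point} now gives, for $t\le T$ and $y=\re\xi$,
\begin{equation}\label{sharp}
\PP(|X_t-X_s|>\gamma,\ t<\tau)\le\frac{CcQ}{\gamma^2}\int_s^tY_r^{-3}\,dr\le\frac{CcQ}{\gamma^2\min(y,1)^2}.
\end{equation}

\subsection{Discarding the old particles}
Fix $t\le T$ and $K\ge1$, and set
\[
y=\sqrt{KcQ},\qquad\ell=(T+1)K^2y,\qquad r=\frac c{K\ell Q}.
\]
Then $y/r=(T+1)K^4Q^2$ and $r\le1/K$. Let $d_t$ be the function $d$ of Section 2 for the map $\phi_t$.

\begin{lemma}\label{young}
We have $\PP(d_t(0)<r,\ t<\tau)\le C/K$.
\end{lemma}
\begin{proof}
Let $s=\max(t-\ell,0)$ and $G=\phi_s^{-1}\circ\phi_t$, and let $d^G$ be the function $d$ for $G$. By \eqref{count} and \eqref{Qbounds},
\[
\EE\bigl[|\{d^G<r\}|;\,t<\tau\bigr]\le Cr(1+\ell Q/c)\le C/K .
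\]
If $s=0$, then $d_t=d^G$ and the lemma follows by rotation invariance.

Suppose $s>0$, so that $y<1$. Let $O=\{\theta:|G(e^{i\theta})|=1\}$. Every singular point of $\phi_t$ which is not singular for $G$ lies in $O$. By Lemma \ref{extend}, any arc joining a point outside $O$ to a point of $O$ meets the singular set of $G$. Hence $d_t=d^G$ outside $O$, and it suffices to show that $\EE[|O|;t<\tau]\le C/K$.

Fix $\xi=y+i\theta$. Apply \eqref{sharp} with $s_0=s$ and $\gamma=1$ to the second and third choices of $U$. Their initial values are $0$ and $\log(y+\ell)$. So on $\{t<\tau\}$, outside an event of probability $C/K$,
\[
|\tilde G'(\xi)|\le e,\qquad\re\tilde G(\xi)\ge\ell/e .
\]
By the one-quarter theorem, $\tilde G(\xi)$ is then within $Cy$ of the boundary of the simply connected domain $\tilde G(\HH)$.

Beurling's estimate \cite{Law} states that Brownian motion started at distance $x$ from the boundary of such a domain travels a distance $x'$ before leaving it with probability at most $C\sqrt{x/x'}$. To exit through the image of $O$, a Brownian motion from $\tilde G(\xi)$ must reach the imaginary axis. So the harmonic measure of $O$ in $\Delta$, seen from $e^\xi$, is at most $C\sqrt{y/\ell}\le C/K$. The average of this harmonic measure over $\theta$ is $|O|$, and taking expectations proves the claim.
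\end{proof}

\subsection{The order of the fluctuations}
\begin{proposition}\label{Qprop}
We have $Q\le C$, uniformly in $c\le1$ and $\sigma\ge0$.
\end{proposition}
\begin{proof}
Let $h(x)=\log|\phi_t'(e^x)|$, so that $v_t=h(\sigma)$, and work on $\{t<\tau\}$. We compare $h$ at three heights.

First, $|h(\sigma\vee y)|\le C$ outside an event of probability $C/K$. If $\sigma\vee y\ge1$, this follows from \eqref{koebe}. Otherwise it follows from \eqref{sharp} applied to $\log|\tilde\phi_t'|$ with $s_0=s=0$, because $\phi_t'(z)=\tilde\phi_t'(\log z)\phi_t(z)/z$ and \eqref{size} bounds the last factor.

Second, \eqref{koebe} gives $|h'(x)|\le3/x$, so $|h(\sigma\vee r)-h(\sigma\vee y)|\le3\log(y/r)$.

Third, if $d_t(0)\ge r$, then $|h(\sigma)-h(\sigma\vee r)|\le2$ by \eqref{flat}.

Combining these with Lemma \ref{young}, for all $K\ge1$,
\[
\PP\bigl(|v_t|>C+6\log Q+12\log K,\ t<\tau\bigr)\le C/K .
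\]
Since $12|\alpha|<1$, integrating this tail gives $Q\le CQ^{6|\alpha|}\le CQ^{1/2}$. As $Q$ is finite, $Q\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fluct}]
The process $\cT_t-t$ is a local martingale with predictable quadratic variation $\int_0^t\av{a_r}dr$. By \eqref{Qbounds}, Proposition \ref{Qprop} and Doob's inequality, $\PP(\tau\le T)\le Cc$. Now apply \eqref{sharp} to $\tilde\phi$ with $s_0=s=0$ and $z=e^\xi$. Here $X_t-X_0=\log(\phi_t(z)/(e^tz))$, and the first assertion follows.

By \eqref{Qbounds}, $\EE N_{T\wedge\tau}\le C/c$, so $cN_T$ is tight. By Jensen's inequality and the identity $\av u=0$ of Corollary \ref{moments}, the total rate before $\tau$ is at least $c^{-1}e^{\alpha\cT_t}\ge c^{-1}e^{-(T+1)}$. Up to time $\tau$, then, $N$ dominates a Poisson process of this rate. Hence $(cN_T)^{-1}$ is tight as $c\to0$.
\end{proof}

\end{document}
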